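\documentclass[a4paper,10pt]{article}
\usepackage[margin=75pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\title{Farey Sequences and Orbits of Points on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
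\maketitle

\begin{abstract}
\noindent
Let $X$ be a K3 surface over a number field with a non-elementary automorphism group, and let $\delta$ be the Hausdorff dimension of the limit set of this group. We determine the growth of the number of points of logarithmic height at most $B$ in every Zariski dense orbit. For a general point this number is asymptotic to $cB^{\delta}$, where $c$ is the integral of a power of the canonical height against the Patterson--Sullivan measure. For an arbitrary point it is asymptotic to $cB^\delta$, $cB^\delta\log B$ or $cB^r$, or it grows exponentially. The case is decided by an invariant $r$ which is read off from the rational curves through the point. The elliptic pencils of $X$ resemble the Farey sequence of a thin group.

\medskip\noindent
{\sc Key words and phrases:} K3 Surfaces; Heights; Orbit Counting; Farey Sequences; Thin Groups; Patterson--Sullivan Measure.
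\end{abstract}

\section{Introduction}

Consider a projective K3 surface $X$ over $\Qb$, a logarithmic Weil height $h$ attached to an ample class $L$, and a group $\Gamma$ of automorphisms of $X$. For an algebraic point $P$ set
\begin{equation}
N_P(B):=\#\{Q\in\Gamma P: h(Q)\le B\}.
\end{equation}
Automorphisms are one of the few available sources of rational points on a K3 surface, and $N_P$ records how many points they supply. Silverman \cite{Sil91} proved that infinite orbits satisfy $N_P(B)\sim c\log B$ on Wehler's surfaces of Picard number two, where $\Gamma$ is infinite dihedral. The problem of finding the growth of $N_P$ for larger groups dates from the 1990s \cite{Bar96}. It is the K3 counterpart of counting solutions of the Markoff and Markoff--Hurwitz equations, which was done by Zagier \cite{Zag82} and by Gamburd, Magee and Ronan \cite{GMR19}. Here we solve it for every Zariski dense orbit on every K3 surface with a non-elementary automorphism group.

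As an example, let $X\subset\PP^1\times\PP^1\times\PP^1$ be a smooth surface of degree $(2,2,2)$, and let $\Gamma$ be generated by the covering involutions of the three projections to $\PP^1\times\PP^1$. Suppose that the fibre classes $E_1,E_2,E_3$ of the projections to $\PP^1$ generate $\Pic(X)$, and that all singular fibres are nodal. Our theorem then says that every infinite orbit satisfies
\begin{equation}
N_P(B)\sim cB\qquad\text{or}\qquad N_P(B)\sim cB\log B .
\end{equation}
The second case occurs exactly when $P$ lies on a nodal fibre of some elliptic pencil and has an infinite orbit under the stabilizer of that fibre. The pencils of this surface are the classes
\begin{equation}
E_{p/q}=p(p+q)E_1+q(p+q)E_2-pqE_3,\qquad \gcd(p,q)=1,
\end{equation}
and $E_{p/q}\cdot(E_1+E_2+E_3)=4(p^2+pq+q^2)$. Thus the pencils of bounded degree form a Farey sequence.

In general $\Gamma$ acts on a hyperbolic space of dimension one less than the Picard number, and it has infinite covolume whenever $X$ contains a smooth rational curve. Lutsko \cite{Lut19} showed that the orbit of a cusp under a Fuchsian group of infinite covolume still behaves like a Farey sequence. It carries a sparse family of Ford circles, it has about $Q^{2\delta}$ elements with denominator below $Q$, and its statistics are governed by the Patterson--Sullivan measure. A similar picture holds, in any dimension, for the elliptic pencils of $X$. The Ford horoballs give each automorphism a continued fraction expansion, and this expansion controls heights. The Farey count gives the contribution of the rational curves. The remaining points are counted as elements of $\Gamma$ in a star-shaped region; a similar count appears in \cite[Section 8]{Lut19}.

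Throughout, $\Gamma<\Aut(X)$ is a \emph{non-elementary, geometrically finite} subgroup, and $\delta>0$ is the Hausdorff dimension of its limit set. The full automorphism group of a K3 surface is always geometrically finite, as a consequence of Sterk's cone theorem \cite{Ste85} (see \cite{Kik24}). The formal statements need some notation and are given in Section \ref{s:growth}. The \textbf{main results} are as follows.

\begin{itemize}
\item \textbf{Growth of orbits:} Let $\Gamma P$ be Zariski dense, and let $r\in\{0,1,2,\dots,\infty\}$ be the rank of $P$, defined in Section \ref{ss:rank}. Theorem \ref{t:main} states that, for some $c>0$,
\begin{equation}
N_P(B)\sim\begin{cases} cB^\delta & \text{if } r<\delta,\\ cB^\delta\log B&\text{if } r=\delta,\\ cB^r&\text{if }\delta<r<\infty,\end{cases}
\end{equation}
and that $\log N_P(B)\asymp B$ if $r=\infty$. A general point has $r=0$ (Proposition \ref{p:general}). The closest earlier work is Baragar's. In \cite{Bar11} he computed the exponent of growth of orbits of points on a family of Picard number three, and identified it with $\delta$. To our knowledge the exponent was known only for particular families. We also know of no earlier asymptotic formula for a non-elementary group, apart from situations in which heights transform exactly linearly.

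\item \textbf{The leading constant:} For $r<\delta$ we express $c$ as an integral of $\hat h_\xi(P)^{-\delta}$ over the limit set, where $\hat h_\xi$ is a canonical height, and we prove that the integral converges. Filip and Tosatti \cite{FT23} constructed such heights on the boundary of the ample cone for surfaces without smooth rational curves, and they considered an invariant of orbits of this shape. Section \ref{s:prelim} is close in spirit to their construction. One cannot expect $\hat h_\xi$ to be linear in $\xi$ \cite{BvL07,CD24}. For this reason the problem does not reduce to counting an orbit of vectors, as the problem of counting curves does \cite{Bar03,Dol16,OS13}.

\item \textbf{Equidistribution of heights:} For $r<\delta$ we also show that the ratios between the heights attached to different divisors have a limiting distribution along the orbit. This distribution is the Patterson--Sullivan measure, whatever the point $P$.
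\end{itemize}

The main new ingredient is Proposition \ref{p:lower}. It says that, away from certain rational curves, the height of $Q\in\Gamma P$ is comparable to the smallest degree of an automorphism taking $P$ to $Q$.

\subsection{The rank of a point}\label{ss:rank}

Call an irreducible curve $C\subset X$ \emph{special} if it is rational and $C^2\le0$. No other rational curve can have an infinite stabilizer $\Gamma_C$. Let $P$ lie on a special curve $C$. By Lemma \ref{l:rank}, the number of points of $\Gamma_CP$ of height at most $B$ either is asymptotic to $aB^k$, for an integer $k\ge0$, or grows exponentially. In the second case put $k=\infty$. The \emph{rank} $r$ of $P$ is the largest value of $k$ over the special curves through $P$, and $r=0$ if there are none.

To see why the rank matters, consider the $n$-th power of an automorphism which translates the fibres of a pencil. It moves a point to height about $n^2$ on a smooth fibre, about $|n|$ on a nodal fibre, and about $\log|n|$ on a cuspidal fibre, provided it has infinite order there. Each of these points then has its own Farey sequence of images in the other pencils.

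\begin{remark}
Since $\Gamma$ may be a proper subgroup of $\Aut(X)$, the results apply to Enriques surfaces by lifting to the K3 cover. We do not obtain error terms, and for $r=\infty$ we find only the order of $\log N_P(B)$.
\end{remark}

\section{Background - The Hyperbolic Space of a K3 Surface}\label{s:background}

Points, curves and automorphisms are defined over $\Qb$, and curves are irreducible. Implied constants depend on $X$, $L$, $\Gamma$ and the choice of heights. In Sections \ref{s:lower} and \ref{s:growth} they may also depend on $P$. We use the following standard facts \cite{Huy16}.

\begin{itemize}
\item The intersection form on $V:=\Pic(X)\otimes\R$ has exactly one positive direction.
\item Every curve has $C^2\ge-2$. If $C^2=-2$ then $C$ is smooth, rational and alone in its class. Otherwise $C$ is nef.
\item A primitive nef class $E$ with $E^2=0$, which we call a \emph{pencil}, is the fibre class of a genus one fibration $X\to\PP^1$. Every curve with $C^2=0$ is such a fibre. The components of singular fibres are special.
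\item $\Aut(X)$ is finitely generated and acts on $V$ with finite kernel. In particular each orbit $\Gamma P$ is defined over a number field, so Northcott's theorem applies to it.
\end{itemize}

Rescale $L$ so that $L^2=1$. Put $\deg x:=x\cdot L$ and $|x|^2:=2(\deg x)^2-x^2$, which defines a Euclidean norm. Let $V^+:=\{x: x^2>0,\ \deg x>0\}$. If $y$ stays in a compact subset of $V^+$, then
\begin{equation}\label{hodge}
|x|\ll 1+|x\cdot y|\qquad\text{whenever } x^2\ge-2,
\end{equation}
because the form is negative definite on $y^\perp$. Degrees of curves are bounded below, so $|C|\asymp\deg C$ for every curve. Only finitely many pencils and special curves have bounded degree.

Let $\HH:=\{x\in V^+:x^2=1\}$, with $\cosh d(x,y)=x\cdot y$. The map $x\mapsto[x]:=x/\deg x$ identifies $\HH$ with the interior of the ball $\overline\HH:=\{x: x^2\ge0,\ \deg x=1\}$. Automorphisms act on $V$ by push-forward, and we put
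\[
\|\gamma\|:=\gamma L\cdot L=\cosh d(L,\gamma L).
\]
Then $\|\gamma^{-1}\|=\|\gamma\|$, $|\gamma x|\le2\|\gamma\||x|$ and $\|\gamma\gamma'\|\le2\|\gamma\|\|\gamma'\|$.

\subsection{Ford Horoballs}

The limit set $\Lambda\subset\partial\overline\HH$ consists of nef classes. A parabolic fixed point of $\Gamma$ is rational, so it equals $[E]$ for a pencil $E$. Let $\cF$ be the set of these pencils, which is our Farey sequence. Let $\Lambda^*$ be the set of non-parabolic limit points.

Let $\cN_R$ be the closed $R$-neighbourhood of the convex hull of $\Lambda$. Geometric finiteness \cite{Bow93} implies that for all $R,\varepsilon>0$
\begin{equation}\label{cocompact}
\{x\in\cN_R: x\cdot E\ge\varepsilon\text{ for all }E\in\cF\}\quad\text{is compact modulo }\Gamma.
\end{equation}
Fix $0<\varepsilon_0<1/2$ smaller than the degree of every pencil, and define the \emph{Ford horoballs}
\[
\cH_E:=\{x\in\HH:x\cdot E<\varepsilon_0\},\qquad E\in\cF.
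\]
They do not meet $\Gamma L$. They are disjoint, since $2(x\cdot E)(x\cdot E')\ge E\cdot E'\ge1$ for $E\neq E'$. By \eqref{cocompact} there is an $R_0$ with the following property: a point which is outside the Ford horoballs, and lies on a geodesic from $L$ to a point of $\Gamma L\cup\Lambda$, is within distance $R_0$ of $\Gamma L$. A ray from $L$ to a point of $\Lambda^*$ is outside the horoballs at arbitrarily large times.

\begin{lemma}\label{l:parabolic}
Let $E\in\cF$, with fibration $\phi:X\to\PP^1$. The stabilizer $\Gamma_E$ has a subgroup $\Pi\cong\Z^k$ of finite index such that $\phi\circ\pi=\phi$ for all $\pi\in\Pi$. If $|\pi|$ denotes word length, then $\|\pi\|\asymp_E1+|\pi|^2$, and $|\pi x|\ll_E(1+|\pi|)|x|$ for $x\in E^\perp$.
\end{lemma}

\begin{proof}
There are at least three singular fibres. Otherwise the period map would be constant, each singular fibre would have Euler number at most $10$, and these numbers could not add up to $24$. So $\Gamma_E$ acts on the base through a finite group. It also acts through a finite group on $E^\perp/\R E$, where it preserves a negative definite lattice. An element $\pi$ which acts trivially there acts on $V$ by
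\[
x\mapsto x+(x\cdot E)a-(x\cdot a)E-\tfrac12a^2(x\cdot E)E
\]
for some $a\in E^\perp/\R E$. The map $\pi\mapsto a$ is a homomorphism with finite kernel and discrete image. This gives $\Pi$, and the formula gives both estimates.
\end{proof}

\subsection{The Patterson--Sullivan Measure}

Sullivan \cite{Sul84} showed that the critical exponent of $\Gamma$ is $\delta$ and that the Bowen--Margulis--Sullivan measure is finite. He also showed that the Patterson--Sullivan probability measure $\nu$ on $\Lambda$, seen from $L$, has no atoms. In particular $\nu(\Lambda^*)=1$. The measure $\nu$ has support $\Lambda$ and satisfies
\begin{equation}\label{conformal}
d\nu([\gamma\xi])=(\deg\gamma\xi)^{-\delta}\,d\nu(\xi).
\end{equation}

\begin{theorem}[{Roblin \cite[Th\'eor\`eme 4.1.1]{Rob03}}]\label{t:roblin}
There is a constant $\kappa>0$ such that, for every continuous function $\Psi$ on $\overline\HH\times\overline\HH$,
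\[
\lim_{T\to\infty}T^{-\delta}\sum_{\gamma\in\Gamma,\ \|\gamma\|\le T}\Psi([\gamma L],[\gamma^{-1}L])=\kappa\iint\Psi\,d\nu\,d\nu .
\]
\end{theorem}

\subsection{The Height Vector}

For the basic properties of heights see \cite[Part B]{HS00}. Choose Weil heights for a basis of $\Pic(X)$ and extend linearly to obtain $h_x$ for $x\in V$. Define $v(Q)\in V$ by $v(Q)\cdot x=h_x(Q)$. After adding a constant multiple of $L$ to $v$ we may assume that $h:=h_L\ge1$. Changing $h$ by a bounded function does not affect our asymptotic formulae. Since $L$ is ample, $|v(Q)|\ll h(Q)$. Functoriality of heights says that
\begin{equation}\label{functorial}
v(\gamma Q)=\gamma v(Q)+O_\gamma(1).
\end{equation}

\section{Preliminary Results}\label{s:prelim}

\subsection{Continued Fractions and Uniform Functoriality}

\begin{lemma}\label{l:cf}
There are finite sets $\Sigma\subset\Gamma$ and $\cF_0\subset\cF$ such that every $\gamma\in\Gamma$ has a factorization $\gamma=s_1\cdots s_m$ with the following properties. Each $s_i$ lies in $\Sigma$ or maps some element of $\cF_0$ into $\cF_0$. If $\gamma_i:=s_1\cdots s_i$, then $\gamma_iL$ is within $R_0$ of the segment from $L$ to $\gamma L$, and
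\[
\sum_{i=1}^m\|\gamma_{i-1}\|\,\|s_i\|\ll\|\gamma\|.
\]
\end{lemma}

\begin{proof}
Parametrize the segment by arc length as $x(t)$, $0\le t\le\ell$. Put $t_0=0$. Let $t_i$ be the least $t\ge\min(t_{i-1}+1,\ell)$ for which $x(t)$ is outside the Ford horoballs, and stop when $t_m=\ell$. Choose $\gamma_i$ with $d(\gamma_iL,x(t_i))\le R_0$, taking $\gamma_0=1$ and $\gamma_m=\gamma$. Put $s_i=\gamma_{i-1}^{-1}\gamma_i$.

If $t_i\le t_{i-1}+1$ then $\|s_i\|$ is bounded. Otherwise $x(t)$ lies in a single horoball $\cH_E$ for $t_{i-1}+1\le t<t_i$. Then $\gamma_{i-1}^{-1}E$ and $\gamma_i^{-1}E$ have bounded degree, and $s_i$ maps the second to the first. Finally $\|\gamma_{i-1}\|\|s_i\|\ll e^{t_i}$, and $\sum_ie^{t_i}\ll e^\ell$.
\end{proof}

\begin{proposition}\label{p:uniform}
Uniformly in $\gamma\in\Gamma$ and $Q\in X$ we have $v(\gamma Q)=\gamma v(Q)+O(\|\gamma\|)$.
\end{proposition}

\begin{proof}
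The error $b(\gamma,Q):=v(\gamma Q)-\gamma v(Q)$ satisfies
\begin{equation}\label{cocycle}
b(\gamma\gamma',Q)=b(\gamma,\gamma'Q)+\gamma\,b(\gamma',Q).
\end{equation}
First fix $E\in\cF_0$, and let $\phi$ and $\Pi$ be as in Lemma \ref{l:parabolic}. A bounded change in $v$ changes $b(\gamma,Q)$ by $O(\|\gamma\|)$. So, while estimating $b$ on $\Pi$, we may assume that $v(Q)\cdot E$ is exactly the height of $\phi(Q)\in\PP^1$. Then $b(\pi,Q)\in E^\perp$ for all $\pi\in\Pi$. Write $\pi$ as a word of length $n=|\pi|$ in the generators. By \eqref{functorial}, \eqref{cocycle} and Lemma \ref{l:parabolic},
\[
|b(\pi,Q)|\ll\sum_{i=1}^{n}i\ll\|\pi\|.
\]

The factors $s_i$ in Lemma \ref{l:cf} lie in $\Sigma$ or in finitely many cosets $g\Pi$ of such groups. Hence $|b(s_i,Q)|\ll\|s_i\|$. Now \eqref{cocycle} gives $|b(\gamma,Q)|\ll\sum_i\|\gamma_{i-1}\|\|s_i\|\ll\|\gamma\|$.
\end{proof}

\subsection{A Convexity Inequality}

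\begin{lemma}\label{l:positive}
For every compact $\mathcal K\subset V^+$ there are a constant $c>0$ and a finite union of $(-2)$-curves, such that $h_x(Q)\ge c\,h(Q)-c^{-1}$ for all $x\in\mathcal K$ and all $Q$ off these curves.
\end{lemma}

\begin{proof}
The set $\mathcal K$ lies in the convex hull of finitely many rational points of $V^+$, so it suffices to treat one rational class $x$. It is big by Riemann--Roch. Hence $x=A+D$, where $A$ is ample and $D$ is an effective $\mathbb Q$-divisor. Nef components of $D$ can be moved into $A$, so we may assume that $D$ is supported on $(-2)$-curves. Now $h_A\ge ch-O(1)$, and $h_D$ is bounded below off the support of $D$.
\end{proof}

The next inequality is a version, for a whole group, of the comparison between $h(Q)$ and $h(\gamma Q)+h(\gamma^{-1}Q)$ used for a single automorphism in \cite{Sil91,Kaw08}.

\begin{corollary}\label{c:convex}
There is a finite union $Z$ of $(-2)$-curves with the following property. Let $g,\gamma\in\Gamma$, and suppose that $gL$ is within $R_0+1$ of the segment from $L$ to $\gamma L$. Then $\|\gamma\|\asymp\|g\|\|g^{-1}\gamma\|$, and for every $Q$ with $g^{-1}Q\notin Z$,
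\[
h(g^{-1}Q)\ll1+\frac{h(Q)}{\|g\|}+\|g\|\,\frac{h(\gamma^{-1}Q)}{\|\gamma\|}.
\]
\end{corollary}

\begin{proof}
The first claim follows from the triangle inequality. Let $x=[g^{-1}L]+[g^{-1}\gamma L]$. Then $\deg x=2$ and $x^2\ge2\|\gamma\|/(\|g\|\|g^{-1}\gamma\|)\gg1$, so $x$ lies in a fixed compact subset of $V^+$. Applying Proposition \ref{p:uniform} twice at the point $g^{-1}Q$ gives
\[
h_x(g^{-1}Q)=\frac{h(Q)}{\|g\|}+\frac{h(\gamma^{-1}Q)}{\|g^{-1}\gamma\|}+O(1).
\]
Now use Lemma \ref{l:positive}.
\end{proof}

\subsection{Canonical Heights}

\begin{proposition}\label{p:canonical}
For each $\xi\in\Lambda^*$ and $P\in X$ there is a number $\hat h_\xi(P)\ge0$ such that
\begin{equation}\label{canonical}
v(\gamma^{-1}P)=\hat h_\xi(P)\,\gamma^{-1}L+o(\|\gamma\|)\qquad\text{as }[\gamma L]\to\xi .
\end{equation}
In particular $h(\gamma^{-1}P)/\|\gamma\|\to\hat h_\xi(P)$. We have $\hat h_\xi(P)=h_\xi(P)+O(1)$ uniformly in $\xi$ and $P$, and $\hat h_{[g\xi]}(gP)=\hat h_\xi(P)/\deg g\xi$ for $g\in\Gamma$.
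\end{proposition}

\begin{proof}
Let $[\gamma L]\to\xi$. If $u\cdot\xi=0$, then $\deg\gamma^{-1}u=u\cdot\gamma L=o(\|\gamma\|)$ while $(\gamma^{-1}u)^2$ is constant, so $|\gamma^{-1}u|=o(\|\gamma\|)$. Therefore every fixed $u\in V$ satisfies $\gamma^{-1}u=(u\cdot\xi)\gamma^{-1}L+o(\|\gamma\|)$.

Fix $g\in\Gamma$ and put $u_g=g\,v(g^{-1}P)$. By Proposition \ref{p:uniform}, $v(\gamma^{-1}P)=\gamma^{-1}u_g+O(gL\cdot\gamma L)$. Hence
\begin{equation}\label{approx}
\limsup_{[\gamma L]\to\xi}\frac{|v(\gamma^{-1}P)-(u_g\cdot\xi)\gamma^{-1}L|}{\|\gamma\|}\ll gL\cdot\xi .
\end{equation}
There are points $gL$ within $R_0$ of the ray to $\xi$ and arbitrarily far along it, and for these $gL\cdot\xi\to0$. By \eqref{approx} the corresponding numbers $u_g\cdot\xi$ converge, and their limit satisfies \eqref{canonical}. Taking $g=1$ in \eqref{approx} gives the comparison with $h_\xi$. The last identity holds because $\|g\gamma\|/\|\gamma\|\to\deg g\xi$.
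\end{proof}

\section{Counting in Star-Shaped Regions}\label{s:count}

Let $S<\Gamma$ be a subgroup and let $F:\Gamma\to(0,\infty)$ be left $S$-invariant. Assume that for each $\xi\in\Lambda^*$ there is a finite limit
\[
f(\xi):=\lim_{[\gamma L]\to\xi}F(\gamma)/\|\gamma\|,
\]
and put $U:=\{\xi\in\Lambda^*:f(\xi)>0\}$. For $\sigma\in S$ we have $f([\sigma\xi])=f(\xi)/\deg\sigma\xi$. So the measure $f^{-\delta}d\nu$ on $U$ is $S$-invariant, by \eqref{conformal}.

No $\xi\in U$ is a limit point of $S$, because $F$ is constant on $S$. It follows that $[\gamma L]\cdot[\sigma^{-1}L]$ is bounded below when $[\gamma L]$ is near $\xi$. In other words
\begin{equation}\label{proper}
\|\sigma\gamma\|\gg_\xi\|\sigma\|\|\gamma\|\qquad\text{for $\sigma\in S$ and $[\gamma L]$ near $\xi$}.
\end{equation}
Thus $S$ acts properly on $U$, and we may define
\[
I:=\int_{S\backslash U}f^{-\delta}\,d\nu\in[0,\infty].
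\]
This means $\int_Uwf^{-\delta}d\nu$, for any Borel function $w\ge0$ with $\sum_{\sigma\in S}w([\sigma\xi])=1$ on $U$.

Let $N(B)$ be the number of cosets $S\gamma$ with $F(\gamma)\le B$. Let $N_\varepsilon(B)$ count those which also have a representative with $F(\gamma)\ge\varepsilon\|\gamma\|$. Theorem \ref{t:roblin} gives $N_\varepsilon(B)\ll_\varepsilon B^\delta$.

\begin{proposition}\label{p:count}
Suppose that
\begin{equation}\label{tight}
e(\varepsilon):=\limsup_{B\to\infty}B^{-\delta}\big(N(B)-N_\varepsilon(B)\big)\longrightarrow0\qquad\text{as }\varepsilon\to0.
\end{equation}
Then $I<\infty$ and $B^{-\delta}N(B)\to\kappa I$. More generally, let $\Psi$ be a bounded function on $S\backslash\Gamma$ and let $\psi$ be continuous on $\overline\HH$. If $\Psi(\gamma)-\psi([\gamma^{-1}L])\to0$ whenever $[\gamma L]$ tends to a point of $U$, then
\[
B^{-\delta}\sum_{S\gamma:\ F(\gamma)\le B}\Psi(\gamma)\longrightarrow\kappa I\int\psi\,d\nu.
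\]
\end{proposition}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\varepsilon/2]$ and to $1$ on $[\varepsilon,\infty)$. Define
\[
w_\varepsilon(\gamma):=\frac{\chi(F(\gamma)/\|\gamma\|)}{\max\big(1,\sum_{\sigma\in S}\chi(F(\gamma)/\|\sigma\gamma\|)\big)} .
\]
Each coset has total weight at most $1$, and those counted by $N_\varepsilon$ have total weight $1$. As $[\gamma L]\to\xi\in\Lambda^*$, the weight $w_\varepsilon(\gamma)$ tends to
\[
w_\varepsilon(\xi):=\frac{\chi(f(\xi))}{\max\big(1,\sum_{\sigma\in S}\chi(f([\sigma\xi]))\big)} .
\]
Indeed the numerator tends to $0$ if $\xi\notin U$, and if $\xi\in U$ then only finitely many $\sigma$ contribute, by \eqref{proper}. Put $I_\varepsilon:=\int_Uw_\varepsilon f^{-\delta}d\nu$,which is finite. The sum $\sum_\sigma w_\varepsilon([\sigma\xi])$ is at most $1$, and equals $1$ when $f(\xi)\ge\varepsilon$. Hence $I_\varepsilon\le I$ and $I_\varepsilon\to I$ as $\varepsilon\to0$.

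Give each triple $([\gamma L],[\gamma^{-1}L],\|\gamma\|/B)$ the mass $B^{-\delta}$. By Theorem \ref{t:roblin}, the resulting measures converge weakly on $\overline\HH\times\overline\HH\times[0,2/\varepsilon]$ to $\kappa\,d\nu(\xi)\,d\nu(\xi')\,d(s^\delta)$. Consider the quantity $w_\varepsilon(\gamma)\Psi(\gamma)\mathbf 1_{F(\gamma)\le B}$. It is bounded, and it vanishes unless $\|\gamma\|/B<2/\varepsilon$. It tends to $w_\varepsilon(\xi)\psi(\xi')\mathbf 1_{sf(\xi)\le1}$ whenever the triple tends to a point $(\xi,\xi',s)$ with $\xi\in\Lambda^*$ and $sf(\xi)\ne1$. Such points have full measure, so
\begin{equation}\label{weighted}
B^{-\delta}\sum_{\gamma\in\Gamma:\ F(\gamma)\le B}w_\varepsilon(\gamma)\Psi(\gamma)\longrightarrow\kappa I_\varepsilon\int\psi\,d\nu .
\end{equation}
Taking $\Psi=1$ gives
\[
\kappa I\le\liminf B^{-\delta}N(B)\le\limsup B^{-\delta}N(B)\le\kappa I_\varepsilon+e(\varepsilon).
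\]
So $I<\infty$. The sum in \eqref{weighted} differs from the sum over cosets by at most $\sup|\Psi|\,(N(B)-N_\varepsilon(B))$. Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\section{The Farey Sequence of Special Curves}\label{s:curves}

Fix $R\ge1$ so large that $\cN_R$ contains $L$ and meets the hyperplane $C^\perp$ for every component $C$ of $Z$. Let $\cC$ consist of the special curves whose class lies in $\cF$, together with the $(-2)$-curves $C$ for which $C^\perp$ meets $\cN_R$. This family is $\Gamma$-invariant.

Every special curve with $\Gamma_C$ infinite belongs to $\cC$. Indeed, if $C^2=0$ then $\Gamma_C$ contains a parabolic element, and if $C^2=-2$ then $\Gamma_C$ has a limit point on the boundary of $C^\perp$. In particular $\cC$ contains all components of the singular fibres of pencils in $\cF$. For $C\in\cC$ put
\[
y_C:=\frac{L}{\deg C}+\frac C2 .
\]

\subsection{Reduction and Counting}

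\begin{lemma}\label{l:reduce}
The family $\cC$ is a finite union of distinct orbits $\Gamma C_1,\dots,\Gamma C_n$. For each $C\in\Gamma C_j$ there is an $\eta_C\in\Gamma$ such that $C=\eta_CC_j$, $\|\eta_C\|\asymp\deg C$, and $\eta_C^{-1}y_C$ lies in a fixed compact subset of $V^+$.
\end{lemma}

\begin{proof}
We have $y_C^2=(\deg C)^{-2}+1+C^2/4\asymp1$, $\deg y_C\asymp\deg C$ and $y_C\cdot C\in\{0,1\}$. Let $y\in\HH$ be the point proportional to $y_C$. If $C^2=0$, then $y$ lies on the ray from $L$ to $[C]\in\Lambda$. If $C^2=-2$, then $y$ is the foot of the perpendicular from $L$ to $C^\perp$, so it is within distance $1$ of any segment joining $L$ to $C^\perp$. In both cases $y\in\cN_{R+1}$.

Next, $y_C\cdot E\ge1/2$ for every $E\in\cF$. This is clear if $C\cdot E\ge1$. If $C\cdot E=0$, then $C$ is contained in a fibre of $E$, so $\deg C\le\deg E$ and $y_C\cdot E\ge1$.

By \eqref{cocompact} there is a $g\in\Gamma$ such that $g^{-1}y_C$ lies in a fixed compact subset of $V^+$. Then $\|g\|\asymp\deg y_C\asymp\deg C$. By \eqref{hodge} the curve $g^{-1}C$ has bounded degree, so it belongs to a fixed finite set. Thus there are finitely many orbits, and we may take $\eta_C=gg'$ with $g'$ in a fixed finite subset of $\Gamma$.
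\end{proof}

The following count is known (compare \cite{OS13,Dol16}). When $C_j$ is a fibre it is the asymptotic formula for a generalized Farey sequence \cite[Section 3.1]{Lut19}.

\begin{corollary}\label{c:farey}
Let $\Phi_j(T):=\#\{C\in\Gamma C_j:\deg C\le T\}$. Then $T^{-\delta}\Phi_j(T)$ tends to a finite limit $\kappa_j$, which is positive if $\Gamma C_j$ is infinite.
\end{corollary}

\begin{proof}
Apply Proposition \ref{p:count} with $S=\Gamma_{C_j}$, $F(\gamma)=\deg\gamma^{-1}C_j$ and $f(\xi)=C_j\cdot\xi$. By Lemma \ref{l:reduce}, $N=N_\varepsilon$ for small $\varepsilon$. If $\kappa_j=0$ then $C_j\in\Lambda^\perp$. This subspace is $\Gamma$-invariant and negative definite, so in that case $\Gamma C_j$ is finite.
\end{proof}

\subsection{Heights on Special Curves}

Identify the normalization of $C_j$ with $\PP^1$. For $Q\in C_j$ let $t_j(Q)\ge0$ be the height of a preimage of $Q$ in $\PP^1$. Since a line bundle on $\PP^1$ is determined by its degree,
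\begin{equation}\label{oncurve}
v(Q)=t_j(Q)\,C_j+O(1)\qquad\text{for }Q\in C_j.
\end{equation}

\begin{lemma}\label{l:special}
There is a constant $c_0$ such that the following hold for all $C\in\Gamma C_j$ and $Q\in C$.
\begin{enumerate}
\item[(a)] $\big|h(Q)/\deg C-t_j(\eta_C^{-1}Q)\big|\le c_0$.
\item[(b)] $h_C(Q)\le c_0\deg C$.
\item[(c)] If $Q$ lies on another curve $C'\in\cC$ with $\deg C'\le\deg C$, then $h(Q)\le c_0\deg C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q'=\eta_C^{-1}Q$ and $t=t_j(Q')$. By Proposition \ref{p:uniform}, Lemma \ref{l:reduce} and \eqref{oncurve} we have $v(Q)=tC+O(\deg C)$, which gives (a). Similarly $v(Q')=\eta_C^{-1}v(Q)+O(\deg C)$. Pairing this with $C_j$ gives $h_C(Q)=tC_j^2+O(\deg C)$, and (b) follows because $C_j^2\le0$.

For (c), note that $C\cdot C'\ge1$, since the curves are distinct and meet at $Q$. The curve $D:=\eta_C^{-1}C'\in\cC$ passes through $Q'$. By \eqref{oncurve} and (b),
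\[
t\,(C\cdot C')=h_D(Q')+O(|D|)\ll|D|.
\]
On the other hand
\[
D\cdot\eta_C^{-1}y_C=\frac{\deg C'}{\deg C}+\frac{C\cdot C'}2\le\frac32\,C\cdot C',
\]
so $|D|\ll C\cdot C'$ by \eqref{hodge}. Hence $t\ll1$, and (c) follows from (a).
\end{proof}

\begin{lemma}\label{l:rank}
Let $C$ be a special curve and let $Q\in C$. The number of points of $\Gamma_CQ$ of height at most $B$ either is asymptotic to $aB^k$, with $a>0$ and $k\ge0$ an integer, or exceeds $e^{aB}$ for some $a>0$ and all large $B$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma_CQ$ is infinite. Then $C\in\cC$ and $Q$ is a smooth point of $C$.

We first check that $\Gamma_C$ is finitely generated. If $C^2=0$ this follows from Lemma \ref{l:parabolic}. Let $C^2=-2$ and $\gamma\in\Gamma_C$. The segment from $L$ to $\gamma L$ stays within a fixed distance of $C^\perp$. So, in the notation of Lemma \ref{l:cf}, the curves $\gamma_i^{-1}C$ have bounded degree. After multiplying each $\gamma_i$ on the right by an element of a fixed finite set, we may assume that $\gamma_i\in\Gamma_C$. The new factors $s_i$ lie in a fixed finite set or in finitely many cosets of groups $\Gamma_C\cap\Gamma_E$. These groups are finitely generated by Lemma \ref{l:parabolic}, and hence so is $\Gamma_C$.

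Thus $\Gamma_C$ acts on the normalization $\PP^1$ through a finitely generated group $G<\mathrm{PGL}_2(\Qb)$. We have $h=(\deg C)t+O(1)$, where $t$ is the height on $\PP^1$.

Suppose that $G$ contains a unipotent element $u\ne1$. Some point $z$ of the orbit is not fixed by $u$. The points $u^mz$ are distinct and have height $O(\log m)$, so the growth is exponential.

Suppose that $G$ contains a free group of rank two. The stabilizer of $Q$ in this free group is solvable, and hence cyclic. So the words of length at most $m$ produce $\gg3^m/m$ distinct points. These have height $O(m)$, and the growth is again exponential.

Otherwise $G$ is virtually solvable, by the Tits alternative, and has no unipotents. In a suitable coordinate, a subgroup of finite index then acts as multiplication by a finitely generated group $A<\Qb^\times$, of rank $k$ say. The orbit is a finite union of cosets $zA$, and $t(z\alpha)=t(\alpha)+O(1)$. The function $t$ extends to a norm on $A\otimes\R$. Counting lattice points in its balls gives $aB^k$.
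\end{proof}

\section{A Lower Bound for the Height}\label{s:lower}

\subsection{Statement}

Fix $P\in X$. For $Q\in\Gamma P$ put
\[
m(Q):=\min\{\|\gamma\|:\gamma^{-1}P=Q\}.
\]
Note that $m(gQ)\le2\|g\|m(Q)$, and that $h(Q)\ll m(Q)$ by Proposition \ref{p:uniform}. Given $M\ge1$, call $Q$ \emph{$M$-deep} if it lies on a curve $C\in\cC$ with $h(Q)>M\deg C$. For $M\ge c_0$ there is at most one such curve, by Lemma \ref{l:special}(c).

\begin{proposition}\label{p:lower}
For every $M\ge1$ there is an $\varepsilon>0$ such that $h(Q)\ge\varepsilon\,m(Q)$ for all $Q\in\Gamma P$ which are not $M$-deep.
\end{proposition}

\subsection{Proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Suppose that the statement is false. Then there are points $Q_k=\gamma_k^{-1}P$, none of them $M$-deep, with
\[
\|\gamma_k\|=m(Q_k),\qquad\theta_k:=h(Q_k)/\|\gamma_k\|\to0.
\]
Since $h\ge1$ we have $\|\gamma_k\|\to\infty$. We may assume that $[\gamma_kL]\to\xi\in\Lambda$. Constants may now depend on $M$.

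\step{1} We claim that if $Q\in\Gamma P$ is not $M$-deep and lies on a curve $C\in\Gamma C_j$, then
\begin{equation}\label{shallow}
m(Q)\ll\deg C .
\end{equation}
Indeed, by Lemma \ref{l:special}(a), the point $\eta_C^{-1}Q\in\Gamma P$ has bounded height. By Northcott's theorem it lies in a fixed finite set, so $m(Q)\ll\|\eta_C\|\ll\deg C$.

\step{2} Let $g\in\Gamma$ be such that $gL$ is within $R_0+1$ of the segment from $L$ to $\gamma_kL$. Put $\eta=g^{-1}\gamma_k$, so that $Q_k=\eta^{-1}(g^{-1}P)$ and $m(Q_k)\asymp\|g\|\|\eta\|$. Since $m(Q_k)\le2\|\eta\|\,m(g^{-1}P)$, we get
\begin{equation}\label{minimal}
m(g^{-1}P)\gg\|g\|.
\end{equation}
If $g^{-1}P$ lies on a curve $C\in\cC$, then $Q_k$ lies on $\eta^{-1}C$, which has degree $O(\|\eta\|\deg C)$. So \eqref{shallow} shows that
\begin{equation}\label{avoid}
g^{-1}P\in C\in\cC\quad\Longrightarrow\quad\|g\|\ll\deg C .
\end{equation}
In particular $g^{-1}P\notin Z$ once $\|g\|$ exceeds a fixed constant. For such $g$, Corollary \ref{c:convex} gives
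\begin{equation}\label{small}
h(g^{-1}P)\ll1+\theta_k\|g\|.
\end{equation}
The constants in these three estimates do not depend on $g$ or $k$.

\step{3} Suppose that $\xi\in\Lambda^*$. There are infinitely many $g\in\Gamma$ with $gL$ within $R_0$ of the ray from $L$ to $\xi$. For each of them Step 2 applies for all large $k$. Letting $k\to\infty$ in \eqref{small} shows that the points $g^{-1}P$ have bounded height, so there are only finitely many of them. This contradicts \eqref{minimal}.

\step{4} Suppose that $\xi=[E]$ with $E\in\cF$. For large $k$ the segment from $L$ to $\gamma_kL$ passes through $\cH_E$, and its point of exit tends to infinity with $k$. Choose $g_k$ with $g_kL$ within $R_0$ of the point of exit. Then $\|g_k\|\to\infty$, and $\deg g_k^{-1}E=g_kL\cdot E$ is bounded.

Consider the fibre of $E$ through $P$. If it is singular, let $C\in\cC$ be a component containing $P$. Then $g_k^{-1}P$ lies on $g_k^{-1}C$, whose degree is at most $\deg g_k^{-1}E$. This contradicts \eqref{avoid}.

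So the fibre is smooth, and we regard it as an elliptic curve with origin $P$. A subgroup $\Pi'$ of finite index in $\Pi$ acts on it by translations. The orbit $\Pi'P$ is then a finitely generated group of algebraic points, and the N\'eron--Tate height is a positive definite quadratic form on $(\Pi'P)\otimes\R$. Hence each $Q\in\Pi'P$ can be written as $\pi^{-1}P$ with $|\pi|^2\ll_E h(Q)$. By Lemma \ref{l:parabolic},
\[
m(Q)\ll_Eh(Q)\qquad\text{for }Q\in\Pi'P .
\]
The pencils $g_k^{-1}E$ take only finitely many values. After passing to a subsequence we may therefore write $g_k=\pi_kg'$, with $\pi_k\in\Pi'$ and $g'$ fixed. Applying a fixed automorphism changes $m$ and $h$ by bounded factors. Combining \eqref{minimal} and \eqref{small} we obtain
\[
\|g_k\|\ll m(g_k^{-1}P)\ll h(g_k^{-1}P)\ll1+\theta_k\|g_k\|,
\]
with constants independent of $k$. This is impossible for large $k$.
\end{proof}

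\section{Growth of Orbits}\label{s:growth}

\subsection{Statement}

\begin{theorem}\label{t:main}
Let $X$ be a projective K3 surface over $\Qb$, and let $\Gamma<\Aut(X)$ be non-elementary and geometrically finite. Let $P\in X(\Qb)$ have a Zariski dense orbit, stabilizer $S$ and rank $r$. Then the following hold as $B\to\infty$.
\begin{enumerate}
\item[(i)] If $r<\delta$, then $N_P(B)\sim cB^\delta$, where
\[
c=\kappa\int_{S\backslash U}\hat h_\xi(P)^{-\delta}\,d\nu(\xi)\in(0,\infty),\qquad U=\{\xi\in\Lambda^*:\hat h_\xi(P)>0\}.
\]
Moreover, for every continuous function $\psi$ on $V$,
\begin{equation}\label{equi}
\frac1{N_P(B)}\sum_{Q\in\Gamma P,\ h(Q)\le B}\psi\Big(\frac{v(Q)}{h(Q)}\Big)\longrightarrow\int\psi\,d\nu .
\end{equation}
\item[(ii)] If $r=\delta$, then $N_P(B)\sim cB^\delta\log B$ for some $c>0$.
\item[(iii)] If $\delta<r<\infty$, then $N_P(B)\sim cB^r$ for some $c>0$.
\item[(iv)] If $r=\infty$, then $\log N_P(B)\asymp B$.
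\end{enumerate}
\end{theorem}

The constants in (ii) and (iii) are given in \eqref{constii} and \eqref{constiii}.

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We count the deep points with Corollary \ref{c:farey}, and the other points with Propositions \ref{p:count} and \ref{p:lower}.

\step{1} Put $A_j:=\Gamma P\cap C_j$. We claim that $A_j$ is a finite union of $\Gamma_{C_j}$-orbits. If $Q\in A_j$, then the pair $(Q,C_j)$ is $\Gamma$-equivalent to a pair $(P,C)$, and hence to $(\eta_C^{-1}P,C_j)$. By Lemma \ref{l:special}(a) the height of $\eta_C^{-1}P$ is bounded independently of $C$. The claim follows from Northcott's theorem.

Special curves outside $\cC$ have finite stabilizers, so the maximum defining $r$ is attained. If $r=\infty$, then Lemma \ref{l:rank} gives $\log N_P(B)\gg B$. A projective space over a number field has only $e^{O(B)}$ points of height at most $B$, and (iv) follows.

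From now on let $r<\infty$, and omit those $j$ for which $A_j$ is empty. By Lemma \ref{l:rank},
\begin{equation}\label{Aj}
\#\{Q\in A_j:t_j(Q)\le T\}\sim a_jT^{r_j},\qquad a_j>0,
\end{equation}
and $r$ is the largest of the $r_j$, or $0$ if no $j$ remains. Each remaining orbit $\Gamma C_j$ is infinite, since its union contains the Zariski dense set $\Gamma P$. So $\kappa_j>0$.

\step{2} Take $M>2c_0+1$, and let $D_M(B)$ be the number of $M$-deep points of $\Gamma P$ of height at most $B$. Each such point is deep on exactly one curve $C\in\cC$. If $C\in\Gamma C_j$, the point equals $\eta_CQ$ for a unique $Q\in A_j$. By Lemma \ref{l:special}(a) we have $D^-\le D_M(B)\le D^+$, where
\begin{equation}\label{deep}
D^\pm:=\sum_j\ \sum_{\substack{Q\in A_j\\ t_j(Q)>M\mp c_0}}\Phi_j\Big(\frac B{t_j(Q)\mp c_0}\Big).
\end{equation}
Note that $\Phi_j(T)\ll T^\delta$ for all $T>0$, and that $\Phi_j(T)=0$ for small $T$.

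We now use Section \ref{s:count} with $F(\gamma)=h(\gamma^{-1}P)$. Then $N=N_P$, and $f(\xi)=\hat h_\xi(P)$ by Proposition \ref{p:canonical}. The function $N_\varepsilon$ counts the points with $h(Q)\ge\varepsilon m(Q)$. By Proposition \ref{p:lower}, for each $M$ and all sufficiently small $\varepsilon$,
\begin{equation}\label{split}
N_P(B)-N_\varepsilon(B)\le D_M(B),\qquad\text{and hence}\qquad N_P(B)=D_M(B)+O_M(B^\delta).
\end{equation}

\step{3} Suppose that $r<\delta$. From \eqref{Aj} and \eqref{deep},
\[
D_M(B)\ll B^\delta\sum_j\ \sum_{\substack{Q\in A_j\\ t_j(Q)>M-c_0}}t_j(Q)^{-\delta}\ll M^{r-\delta}B^\delta .
\]
Since $M$ is arbitrary, \eqref{split} gives \eqref{tight}. By Proposition \ref{p:count}, $c$ is finite and $B^{-\delta}N_P(B)\to c$.

To see that $c>0$, fix distinct points $\xi_1,\xi_2\in\Lambda$, so that $\xi_1+\xi_2\in V^+$. The orbit is Zariski dense, so it has points of arbitrarily large height off any finite union of curves. By Lemma \ref{l:positive}, $h_{\xi_1}+h_{\xi_2}$ is unbounded above on $\Gamma P$. Since $\hat h_\xi=h_\xi+O(1)$, there are a point $Q\in\Gamma P$ and a non-empty open subset of $\Lambda$ such that $\hat h_\xi(Q)>0$ for all $\xi\in\Lambda^*$ in this subset. The subset has positive measure. By equivariance $\nu(U)>0$, and so $c>0$.

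For \eqref{equi}, take $\Psi(\gamma)=\psi\big(v(\gamma^{-1}P)/h(\gamma^{-1}P)\big)$ in Proposition \ref{p:count}. This function is bounded because $|v|\ll h$. It satisfies the remaining hypothesis by \eqref{canonical}. This proves (i).

\step{4} Suppose that $r=\delta$, and fix $M$. In \eqref{deep}, the indices with $r_j<\delta$ contribute $O(B^\delta)$. If $r_j=\delta$, then \eqref{Aj} gives
\[
\sum_{Q\in A_j,\ 1\le t_j(Q)\le B}t_j(Q)^{-\delta}\sim\delta a_j\log B .
\]
For any fixed $T_0$, the terms of \eqref{deep} with $t_j(Q)>B/T_0$ contribute $O_{T_0}(B^\delta)$. In the other terms we insert Corollary \ref{c:farey}, and then let $T_0\to\infty$. This shows that both $D^+$ and $D^-$ are asymptotic to $cB^\delta\log B$, where
\begin{equation}\label{constii}
c=\delta\sum_{j:\ r_j=\delta}a_j\kappa_j>0.
\end{equation}
Now (ii) follows from \eqref{split}.

\step{5} Suppose that $\delta<r<\infty$, and fix $M$. Interchanging the order of summation gives
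\[
D^\pm=\sum_j\sum_{C\in\Gamma C_j}\#\Big\{Q\in A_j: M\mp c_0<t_j(Q)\le\frac B{\deg C}\pm c_0\Big\}.
\]
A term vanishes unless $B/\deg C\ge1$, and then it is $O\big((B/\deg C)^r\big)$. The series $\sum_C(\deg C)^{-r}$ converges by Corollary \ref{c:farey}. By dominated convergence and \eqref{Aj}, both $B^{-r}D^+$ and $B^{-r}D^-$ tend to
\begin{equation}\label{constiii}
c=\sum_{j:\ r_j=r}a_j\sum_{C\in\Gamma C_j}(\deg C)^{-r}>0.
\end{equation}
Together with \eqref{split} this proves (iii).
\end{proof}

\subsection{General Points}

The special curves form a countable family, and $X(\Qb)$ is countable too. So it is not obvious that points of rank zero exist. The next proposition shows that they are plentiful.

\begin{proposition}\label{p:general}
Let $Y\subset X$ be an ample curve. Every $P\in Y(\Qb)$ of sufficiently large height has rank $0$ and a Zariski dense orbit. For these points $N_P(B)\sim cB^\delta$.
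\end{proposition}

\begin{proof}
Heights on a curve attached to divisors of the same positive degree are asymptotic to each other. Hence $v(P)/h(P)\to[Y]$ as $h(P)\to\infty$ with $P\in Y$. Since $Y$ is ample, $Y\cdot C\gg|C|$ for all curves $C$. So, once $h(P)$ is large, $h_C(P)\gg h(P)\deg C$ for all curves $C$. By Lemma \ref{l:special}(b), $P$ lies on no curve of $\cC$. Thus $r=0$.

In the same way $\hat h_\xi(P)=h_\xi(P)+O(1)>0$ for all $\xi\in\Lambda^*$, so $\Gamma P$ is infinite. If it were not Zariski dense, then $P$ would lie on a curve $C$ whose stabilizer has finite index in $\Gamma$. A non-elementary group fixes no class with $C^2\ge0$. So $C$ would be a $(-2)$-curve with infinite stabilizer, and hence a member of $\cC$, which is a contradiction.
\end{proof}

\begin{remark}
If $X$ has Picard number $\rho\ge3$ and contains no smooth rational curve, then $\Aut(X)$ acts as a lattice and $\delta=\rho-2$. The stabilizer of a fibre is virtually abelian of rank $\rho-2$. So in Theorem \ref{t:main} the only possibilities are $cB^{\rho-2}$, $cB^{\rho-2}\log B$ and exponential growth, and the last requires a cuspidal fibre. The example in Section 1 has $\rho=3$ and no cuspidal fibres.
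\end{remark}

\small
\begin{thebibliography}{GMR19}

\bibitem[Bar96]{Bar96} A.~Baragar. Rational points on K3 surfaces in $\PP^1\times\PP^1\times\PP^1$. \emph{Math. Ann.} 305 (1996).

\bibitem[Bar03]{Bar03} A.~Baragar. Orbits of curves on certain K3 surfaces. \emph{Compositio Math.} 137 (2003).

\bibitem[Bar11]{Bar11} A.~Baragar. Orbits of points on certain K3 surfaces. \emph{J. Number Theory} 131 (2011).

\bibitem[BvL07]{BvL07} A.~Baragar and R.~van Luijk. K3 surfaces with Picard number three and canonical vector heights. \emph{Math. Comp.} 76 (2007).

\bibitem[Bow93]{Bow93} B.~H. Bowditch. Geometrical finiteness for hyperbolic groups. \emph{J. Funct. Anal.} 113 (1993).

\bibitem[CD24]{CD24} S.~Cantat and R.~Dujardin. Finite orbits for large groups of automorphisms of projective surfaces. \emph{Compositio Math.} 160 (2024).

\bibitem[Dol16]{Dol16} I.~Dolgachev. Orbital counting of curves on algebraic surfaces and sphere packings. In \emph{K3 Surfaces and Their Moduli}, Progr. Math. 315, Birkh\"auser, 2016.

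\bibitem[FT23]{FT23} S.~Filip and V.~Tosatti. Canonical currents and heights for K3 surfaces. \emph{Camb. J. Math.} 11 (2023).

\bibitem[GMR19]{GMR19} A.~Gamburd, M.~Magee and R.~Ronan. An asymptotic formula for integer points on Markoff--Hurwitz varieties. \emph{Ann. of Math.} 190 (2019).

\bibitem[HS00]{HS00} M.~Hindry and J.~H. Silverman. \emph{Diophantine Geometry: An Introduction}. Springer, 2000.

\bibitem[Huy16]{Huy16} D.~Huybrechts. \emph{Lectures on K3 Surfaces}. Cambridge University Press, 2016.

\bibitem[Kaw08]{Kaw08} S.~Kawaguchi. Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint. \emph{Amer. J. Math.} 130 (2008).

\bibitem[Kik24]{Kik24} K.~Kikuta. Geometrical finiteness for automorphism groups via cone conjecture. Preprint, 2024.

\bibitem[Lut19]{Lut19} C.~Lutsko. Farey sequences for thin groups. arXiv:1907.01854, 2019.

\bibitem[OS13]{OS13} H.~Oh and N.~A. Shah. Equidistribution and counting for orbits of geometrically finite hyperbolic groups. \emph{J. Amer. Math. Soc.} 26 (2013).

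\bibitem[Rob03]{Rob03} T.~Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. \emph{M\'em. Soc. Math. Fr.} 95 (2003).

\bibitem[Sil91]{Sil91} J.~H. Silverman. Rational points on K3 surfaces: a new canonical height. \emph{Invent. Math.} 105 (1991).

\bibitem[Ste85]{Ste85} H.~Sterk. Finiteness results for algebraic K3 surfaces. \emph{Math. Z.} 189 (1985).

\bibitem[Sul84]{Sul84} D.~Sullivan. Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups. \emph{Acta Math.} 153 (1984).

\bibitem[Zag82]{Zag82} D.~Zagier. On the number of Markoff numbers below a given bound. \emph{Math. Comp.} 39 (1982).

\end{thebibliography}

\end{document}
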